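\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\sq}{\hfill$\square$\medskip}
\renewcommand{\Re}{{\rm Re}\,}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Completeness of Floquet solutions\\ for time periodic viscous flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Floquet solutions of linear parabolic equations with time periodic coefficients. The two models are the Navier--Stokes equations linearized at a periodic flow and the advection-diffusion equation. Completeness of these solutions is known under spectral gap conditions, which already fail on the square torus. We prove that, for every Lipschitz flow and every viscosity outside a set of Hausdorff dimension zero, the Floquet exponents obey the Weyl law in dimensions $2$ and $3$, and the Floquet solutions are complete in dimension $2$. This answers a problem of Yudovich for plane flows and almost every viscosity. The method also gives exponential lower bounds for passive scalars in non periodic flows.
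\end{abstract}

\section{Introduction}

Consider the two families of equations
\begin{align}
&\partial_tv-\kappa\triangle v+u\cdot\nabla v+v\cdot\nabla u+\nabla p=0,\qquad {\rm div}\,v=0,\label{ns}\\
&\partial_tv-\kappa\triangle v+u\cdot\nabla v=0,\label{ad}
\end{align}
in a flat torus or a smooth bounded domain $\Omega\subset\R^d$. Here $\kappa>0$ is a parameter and $u(t,x)$ is a real divergence free vector field, $T$-periodic in $t$. We assume that $u$ is bounded, and for (\ref{ns}) that $\nabla_xu$ is bounded too. The system (\ref{ns}) governs the stability of the flow $u$ in a fluid of viscosity $\kappa$. The scalar equation (\ref{ad}) describes a tracer carried by this flow.

A Floquet solution has the form $e^{-\eta t}\sum_{k\le l}t^kp_k(t)$, with $T$-periodic $p_k$. The number $e^{-\eta T}$ is its multiplier and $\Re\eta$ is its exponent. For (\ref{ad}) these are the ``strange eigenmodes'' of mixing theory \cite{pi,liha}. Our question is: ``are there Floquet solutions, and do their initial values span the whole space?'' For (\ref{ns}) this is one of the eleven problems of Yudovich \cite{yu}.

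Scalar equations in one space variable were treated in \cite{chlm}. In several variables the available results, which go back to Miloslavskii \cite{mi} (see \cite[Chapter 5]{ku}, and \cite{liha} for (\ref{ad})), are of the following type. We write $\lambda_j$ for the eigenvalues of the Stokes or Laplace operator.
\begin{theorem}
There is a constant $K$, depending on $\Omega$ and on the bounds for $u$, such that the Floquet solutions are complete if $\kappa(\lambda_{n+1}-\lambda_n)\geq K\sqrt{\lambda_{n+1}}$ for infinitely many $n$.
\end{theorem}
On the square torus the gaps are ${\cal O}(\lambda_n^{1/4})$, so this hypothesis holds for no $\kappa$. Without it, an abstract equation of the same kind may have no multiplier at all \cite{ekz}. For a general flow and small $\kappa$ we know no earlier result which gives a single multiplier for (\ref{ns}), or a non constant Floquet solution of (\ref{ad}).

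Call a subset of $]0,\infty[$ \emph{negligible} if its Hausdorff dimension is zero. In this paper we fix an arbitrary flow $u$ and prove the following, for both equations.
\begin{itemize}
\item There are infinitely many multipliers, except for countably many $\kappa$ (Theorem \ref{exist}).
\item For $d=2,3$ and $\kappa$ outside a negligible set, the $j$-th exponent is asymptotic to $\kappa\lambda_j$ (Theorem \ref{weyl}).
\item For $d=2$ and $\kappa$ outside a negligible set, the Floquet solutions are complete, and no non zero solution decays faster than exponentially (Theorem \ref{complete} and Corollary \ref{decay}).
\end{itemize}
Exceptional values of $\kappa$ do occur in the abstract setting of our proofs. We do not know whether they occur for (\ref{ns}), and completeness for $d=3$ remains open.

The last section deals with (\ref{ad}) when $u$ is not periodic. Miles and Doering \cite{mido} predicted that the scalar decays at most exponentially, with a rate of order $\Vert u\Vert^2/\kappa$ for flows of bounded energy. The general lower bound is only doubly exponential \cite{po,mido}, and Rowan \cite{ro} showed that it is attained by a bounded plane flow adapted to a prescribed $\kappa$. For stochastic Navier--Stokes flows the rate is bounded by a negative power of $\kappa$ \cite{hpry}. We obtain the predicted rate for every flow, on average over $\kappa$.

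Our argument resembles the method of Aboud and Robert \cite{abro} for nonlinear eigenvalue problems, which develops an idea of \cite{chhela}. Eigenvalues exist as soon as a trace is not zero, a criterion which we use in Theorem \ref{exist}. In their work this is checked by an expansion in a parameter, and a coefficient beyond the leading one controls their density. Here the traces are those of exterior powers of the period map, the small parameter is $1/\kappa$, and the useful coefficient is that of $1/\kappa$. We return to finite $\kappa$ through complex values of the parameter, as Herman \cite{he} did for Lyapunov exponents and Christiansen \cite{chr} for resonances. Complex diffusivities also appear in homogenization \cite{avma}. The volume and cone estimates which we use are classical tools in the theory of attractors \cite{te}.

\section{Periodic eigenvalue problems}

This section fixes the setting and collects known facts; see \cite{gokr,si,te}. In a complex Hilbert space $\cH$ we consider
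\begin{equation}\label{eq}
v'+\kappa Av+B(t)v=0,\qquad \Re\kappa>0,
\end{equation}
under the following assumptions.
\begin{itemize}
\item[(A)] $A$ is self-adjoint, with an orthonormal basis of eigenvectors $e_j$ and eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$. Moreover $\lambda_j\sim c_Aj^{2/d}$, with $c_A>0$ and $d\geq2$.
\item[(B)] $B(t):D(A^{1/2})\to\cH$ is strongly measurable in $t$. There are self-adjoint operators $S(t)$, $\Vert S(t)\Vert\le b$, such that $B^\dagger=2S-B$ satisfies, on $D(A^{1/2})$,
$$
\langle Bv,w\rangle=\langle v,B^\dagger w\rangle,\qquad
\Vert Bv\Vert,\ \Vert B^\dagger v\Vert\le\beta\Vert A^{1/2}v\Vert .
$$
\end{itemize}
Increasing $\beta$, we assume $b\le\beta\sqrt{\lambda_1}$. We put $\sigma_n=\lambda_1+\cdots+\lambda_n$. Except in Sections 3 and 7, $B$ is $T$-periodic.

For (\ref{ns}), $\cH$ is the space of solenoidal $L^2$ fields, of mean zero on the torus, and $A$ is the Stokes operator, with the no-slip condition if there is a boundary. Its eigenvalues satisfy (A) by \cite{me}. The operator $S(t)$ is multiplication by the symmetric part of $\nabla u$, followed by the Leray projection. For (\ref{ad}), $\cH$ consists of the $L^2$ functions of mean zero and $A=-\triangle$. If there is a boundary we take the Neumann condition and $u$ tangent to it. In this case $b=0$.

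For each initial value in $\cH$, (\ref{eq}) has a unique solution $v(t)=U_\kappa(t)v(0)$ in $C([0,\infty[;\cH)\cap L^2_{\rm loc}([0,\infty[;D(A^{1/2}))$. At each time it is the weak limit of its Galerkin approximations in the spaces spanned by $e_1,\dots,e_N$. These are holomorphic in $\kappa$ and locally uniformly bounded, so $U_\kappa(t)$ is holomorphic. The Galerkin systems satisfy (B) with the same constants. \emph{All the differential inequalities in Sections 2 and 3 are written for these finite systems}; the resulting bounds pass to the weak limit.

\begin{proposition}\label{basic}
For every $n\geq1$ and $t\geq0$,
\begin{equation}\label{vol}
\Vert\wedge^nU_\kappa(t)\Vert\le\exp\bigl(-t\sigma_n\Re\kappa+tbn\bigr).
\end{equation}
For real $\kappa>0$, the operators $U_\kappa(t)$ and $U_\kappa(t)^*$ are injective.
\end{proposition}
{\bf Proof.} Let $v_1,\dots,v_n$ be independent solutions and $\Pi(t)$ the orthogonal projection on their span. Liouville's formula reads
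\begin{equation}\label{liou}
\frac d{dt}\log\Vert v_1\wedge\cdots\wedge v_n\Vert=-\Re\kappa\,\Tr(A\Pi)-\Tr(S\Pi).
\end{equation}
We have $\Tr(A\Pi)\geq\sigma_n$ and $\vert\Tr(S\Pi)\vert\le bn$. The norm of $\wedge^nU$ is the supremum over decomposable unit vectors, so (\ref{vol}) follows. Injectivity is the classical backward uniqueness, recalled in the Appendix. \sq

The period map is $M_\kappa=U_\kappa(T)$. By (\ref{vol}) its $n$-th singular value is at most $\exp(Tb-T\Re\kappa\,\sigma_n/n)$. Hence $M_\kappa$ is trace class, locally uniformly in $\kappa$. The Floquet solutions are generated by the root vectors of its non zero eigenvalues, which are the multipliers.

We list the multipliers $\mu_j(\kappa)$ by decreasing modulus, with algebraic multiplicity, and complete the list by zeros if it is finite. Put
$$
\chi_j(\kappa)=-\frac1T\log\vert\mu_j(\kappa)\vert,\qquad
h_n(\kappa)=\chi_1(\kappa)+\cdots+\chi_n(\kappa)\in\,]-\infty,+\infty].
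$$
The non zero eigenvalues of $\wedge^nM_\kappa$ are the non zero products $\mu_{j_1}\cdots\mu_{j_n}$, $j_1<\dots<j_n$. So Lidskii's theorem and the spectral radius formula give
\begin{align}
\Tr(\wedge^nM_\kappa^m)&=\sum_{j_1<\dots<j_n}(\mu_{j_1}\cdots\mu_{j_n})^m,\label{lid}\\
h_n(\kappa)&=-\lim_{m\to\infty}\frac1{mT}\log\Vert\wedge^nM_\kappa^m\Vert .\label{rad}
\end{align}
In particular $h_n(\kappa)\geq\kappa\sigma_n-bn$ for $\kappa>0$.

\begin{remark}
There may be no multiplier. The following example is a version of the one in \cite{ekz}. Take $\lambda_j=j$ and $T=2$. Group the basis vectors in pairs $(e_j,e_{j+1})$, with $j$ odd for $0<t<1$ and $j$ even for $1<t<2$. On each pair let
$$
B=\begin{pmatrix}1/2&-\pi/2\\ \pi/2&-1/2\end{pmatrix},
$$
and let $Be_1=0$ for $1<t<2$. For $\kappa=1$ each half period exchanges the two lines of every pair. So $M_1$ shifts the lines $\C e_j$ along the chain $\cdots\to4\to2\to1\to3\to5\to\cdots$. Then $\Tr M_1^m=0$ for all $m\geq1$, and $M_1$ has no non zero eigenvalue. Assumptions (A) and (B) hold with $d=2$.
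\end{remark}

\section{Large viscosity estimates}

Choose a level $E>\lambda_1$ which is not an eigenvalue of $A$. Let $n=n(E)$ be the number of eigenvalues below $E$, $P$ the corresponding spectral projection, and $Q=1-P$. We put
$$
\delta={\rm dist}(E,{\rm Sp}\,A),\qquad \omega=\beta\sqrt E,\qquad \kappa_E=3\omega/\delta .
$$
Then $b$, $\Vert BP\Vert$ and $\Vert B^\dagger P\Vert$ are at most $\omega$. The trace which we study is
$$
D_t(\kappa)=\Tr\bigl(\wedge^nP\,\wedge^nU_\kappa(t)\bigr)=\det\bigl(\langle U_\kappa(t)e_i,e_j\rangle\bigr)_{i,j\le n}.
$$
It is holomorphic for $\Re\kappa>0$, and $\vert D_t\vert\le\Vert\wedge^nU_\kappa(t)\Vert$. For an operator $X$ we use the sum from second order perturbation theory,
$$
[X]^2=\sum_{i\le n<j}\frac{\vert\langle Xe_i,e_j\rangle\vert^2}{\lambda_j-\lambda_i}.
$$
Given $a>0$, let $w$ be the number of $j$ with $\vert\lambda_j-E\vert\le2b/a$, and put
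\begin{gather*}
\tau(t)=\int_0^t\Tr(SP)\,ds,\qquad c(t)=\int_0^t\bigl([B]^2+[B^\dagger]^2\bigr)ds,\\
\varepsilon(t)=bwt+\frac2a\int_0^t[S]^2ds .
\end{gather*}
If $b=0$, then $\tau=\varepsilon=0$.

\begin{theorem}\label{est}
For every $t>0$,
\begin{align}
\log\vert D_t(\kappa)\vert&\le-t\sigma_n\Re\kappa-\tau(t)+\varepsilon(t)&&\text{if }\Re\kappa\geq a,\label{up}\\
\log\vert D_t(\kappa)\vert&\geq-t\sigma_n\kappa-\tau(t)-c(t)/\kappa&&\text{if $\kappa$ is real, }\kappa\geq\kappa_E .\label{low}
\end{align}
\end{theorem}

The lower bound requires the following cone property.

\begin{lemma}\label{cone}
Let $\kappa\geq\kappa_E$ and let $v$ be a solution with $\Vert Qv(0)\Vert\le\Vert Pv(0)\Vert$. Then for $t\geq0$,
$$
\Vert Qv(t)\Vert\le\Vert Pv(t)\Vert,\qquad \Vert Pv(t)\Vert\geq e^{-(\kappa E+2\omega)t}\Vert Pv(0)\Vert .
$$
\end{lemma}
{\bf Proof.} With $p=\Vert Pv\Vert$ and $q=\Vert Qv\Vert$ we have
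\begin{align*}
\tfrac12(q^2)'&\le-\kappa(E+\delta)q^2+bq^2+\omega pq,\\
\tfrac12(p^2)'&\geq-\kappa(E-\delta)p^2-bp^2-\omega pq .
\end{align*}
Since $\kappa\delta\geq b+\omega$, subtraction gives $(q^2-p^2)'\le-2\kappa E(q^2-p^2)$. So $q\le p$ at all times. The second inequality then gives the bound on $p$. \sq

\noindent{\bf Proof of Theorem \ref{est}.} We begin with (\ref{up}). For $b=0$ it follows from (\ref{vol}), so let $b>0$. Let $\Pi$ be an orthogonal projection of rank $n$, and put $R=\Pi-P$. Then $PRP\le0\le QRQ$, and
$$
x_j:=\vert\langle Re_j,e_j\rangle\vert=\Vert Re_j\Vert^2\le1 .
$$
Since $\Tr R=0$, we have
$$
G:=\Tr(AR)=\sum_j\vert\lambda_j-E\vert\,x_j\geq\sum_{i\le n<j}(\lambda_j-\lambda_i)\vert\langle Re_i,e_j\rangle\vert^2 .
$$
We estimate separately the diagonal and the off-diagonal blocks of $R$:
\begin{align*}
\vert\Tr\,S(PRP+QRQ)\vert&\le b\sum_jx_j\le bw+\frac a2G,\\
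\vert\Tr\,S(PRQ+QRP)\vert&\le2[S]\sqrt G\le\frac2a[S]^2+\frac a2G .
\end{align*}
So for $\Re\kappa\geq a$,
$$
\Re\kappa\,\Tr(A\Pi)+\Tr(S\Pi)\geq\sigma_n\Re\kappa+\Tr(SP)-bw-\frac2a[S]^2 .
$$
Integrating (\ref{liou}), with $v_j(0)=e_j$, we obtain (\ref{up}).

Now let $\kappa\geq\kappa_E$. We use the indices $-$ and $+$ for the blocks of an operator in the decomposition $P+Q=1$. By Lemma \ref{cone}, $Y=PU_\kappa(t)P$ is invertible on $P\cH$, and $Z=QU_\kappa(t)PY^{-1}$ has norm at most $1$. We have $Y(0)=1$, $Z(0)=0$ and
\begin{align}
Y'&=-(\kappa A_-+B_{--}+B_{-+}Z)Y,\label{Y}\\
Z'&=-\kappa(A_+Z-ZA_-)-B_{+-}-B_{++}Z+ZB_{--}+ZB_{-+}Z .\label{Z}
\end{align}
Let $\Vert Z\Vert_2$ be the Hilbert--Schmidt norm, and put
$$
\Vert Z\Vert_*^2=\sum_{i\le n<j}(\lambda_j-\lambda_i)\vert\langle Ze_i,e_j\rangle\vert^2\geq2\delta\Vert Z\Vert_2^2 .
$$
Take the real part of the Hilbert--Schmidt product of (\ref{Z}) with $Z$. The blocks $B_{++}$ and $B_{--}$ contribute only through $S$, and $\Vert ZB_{-+}\Vert\le\omega$. Hence
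\begin{align*}
\tfrac12\bigl(\Vert Z\Vert_2^2\bigr)'&\le-\kappa\Vert Z\Vert_*^2+[B]\,\Vert Z\Vert_*+(2b+\omega)\Vert Z\Vert_2^2\\
&\le-\frac\kappa2\Vert Z\Vert_*^2+[B]\,\Vert Z\Vert_* .
\end{align*}
After integration, the Cauchy--Schwarz inequality gives
$$
\int_0^t\Vert Z\Vert_*^2\,ds\le\frac4{\kappa^2}\int_0^t[B]^2ds .
$$
Since $\vert\Tr(B_{-+}Z)\vert\le[B^\dagger]\,\Vert Z\Vert_*$, it follows that $\int_0^t\vert\Tr(B_{-+}Z)\vert\,ds\le c(t)/\kappa$. Finally $D_t=\det Y$, and (\ref{Y}) gives
$$
\log\vert D_t\vert=-t\sigma_n\kappa-\tau(t)-\Re\int_0^t\Tr(B_{-+}Z)\,ds .
$$
This proves (\ref{low}). \sq

\section{A trace inequality}

The estimate (\ref{low}) holds only above the threshold $\kappa_E$, which may be very large. In this section we transfer it to bounded $\kappa$. The transfer costs a factor $\kappa_E$, and this is compensated by the factor $1/\kappa$ in (\ref{low}).

We say that a probability measure $\nu$ is \emph{admissible} if it has compact support in $]0,\infty[$ and if, for some $C,s>0$, $\nu(I)\le C\vert I\vert^s$ for all intervals $I$. By Frostman's lemma, a Borel set which is null for every admissible measure is negligible. The next statement is proved in the Appendix.

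\begin{proposition}\label{pot}
Let $\nu$ be admissible. There are positive constants $c_\nu,C_\nu,R_\nu$ with the following property. Let $f$ be holomorphic for $\Re\kappa>0$, with $\vert f\vert\le1$. Assume that $\kappa_0\log(1/\vert f(\kappa_0)\vert)\le m$ for some $\kappa_0\geq R_\nu$ and some $m>0$. Then
$$
\int\log\frac1{\vert f\vert}\,d\nu\le C_\nu m,\qquad
\int\exp\Bigl(\frac{c_\nu}m\log\frac1{\vert f\vert}\Bigr)d\nu\le C_\nu .
$$
\end{proposition}

\begin{theorem}\label{trace}
Assume that $d\le3$ or $b=0$. Let $\nu$ be admissible and $q>1$. There is a constant $C$ such that, for every large $L$, some level $E\in[L,qL]$ satisfies, with $n=n(E)$,
\begin{equation}\label{main}
\boxed{\int\bigl(h_n(\kappa)-\kappa\sigma_n+bn\bigr)\,d\nu(\kappa)\le Cn .}
\end{equation}
The integrand is non negative.
\end{theorem}
{\bf Proof.} Take $a=\frac12\min{\rm supp}\,\nu$, $I=[L,qL]$ and $N=n(2qL)$. By (A), $N$ and the numbers $n(E)$, $E\in I$, are all comparable to $L^{d/2}$. The constants below do not depend on $L$ or $t$.

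We first choose $E$. A pair $(i,j)$ occurs in $[X]^2$ exactly when $\lambda_i<E<\lambda_j$. So integration in $E$ removes the small denominators:
$$
\int_I[X]^2dE\le\sum_{\lambda_i<qL}\Vert Xe_i\Vert^2 .
$$
We also have $\int_Iw\,dE\le4bN/a$ for large $L$. Therefore
$$
\int_Ic(T)\,dE\le2T\beta^2qLN,\qquad \int_I\varepsilon(T)\,dE\le6Tb^2N/a .
$$
Moreover $\delta\geq\vert I\vert/(8N)$ outside a subset of $I$ of measure at most $\vert I\vert/4$. By Chebyshev's inequality we can choose $E\in I$ such that
$$
c(T)\le CN,\qquad \varepsilon(T)\le Cb^2N/L,\qquad \kappa_E\le\kappa_0:=CN/\sqrt L .
$$
Note that $\kappa_0\to\infty$ as $L\to\infty$. Our assumption on $d$ and $b$ gives
$$
\kappa_0\,\varepsilon(T)\le Cb^2N^2L^{-3/2}\le CN .
$$

Let $t$ be a positive multiple of $T$, and put
$$
f(\kappa)=D_t(\kappa)\exp\bigl(t\sigma_n\kappa+\tau(t)-\varepsilon(t)\bigr).
$$
By Theorem \ref{est} and periodicity, $\vert f\vert\le1$ for $\Re\kappa\geq a$, and
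$$
\kappa_0\log\frac1{\vert f(\kappa_0)\vert}\le\kappa_0\,\varepsilon(t)+c(t)\le Ctn .
$$
We apply Proposition \ref{pot} to $f(a+\cdot)$, with the translated measure and the point $\kappa_0-a$. This gives $\int\log(1/\vert f\vert)\,d\nu\le Ctn$.

For real $\kappa\geq a$, we use (\ref{vol}), $\vert D_t\vert\le\Vert\wedge^nU_\kappa(t)\Vert$ and $\vert\tau(t)\vert\le tbn$ to get
$$
0\le-\frac1t\log\Vert\wedge^nU_\kappa(t)\Vert-\kappa\sigma_n+bn\le\frac1t\log\frac1{\vert f(\kappa)\vert}+2bn .
$$
Let $t\to\infty$. Formula (\ref{rad}) and Fatou's lemma give (\ref{main}). \sq

\section{The density of multipliers}

\begin{theorem}\label{exist}
For every $n$, the set of $\kappa>0$ for which there are fewer than $n$ multipliers is discrete in $]0,\infty[$. So there are infinitely many multipliers, except for countably many $\kappa$.
\end{theorem}
{\bf Proof.} We may increase $n$ so that $n=n(E)$ for some level $E$. By (\ref{low}) and (\ref{rad}), $h_n(\kappa_E)<\infty$. So the trace class operator $\wedge^nM_{\kappa_E}$ has a non zero eigenvalue, and the power sums (\ref{lid}) cannot all vanish at $\kappa_E$. Thus for some $m$ the holomorphic function $\kappa\mapsto\Tr(\wedge^nM_\kappa^m)$ is not identically zero. Away from its zeros, (\ref{lid}) shows that there are at least $n$ multipliers. \sq

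\begin{theorem}\label{weyl}
Assume that $d\le3$ or $b=0$. For $\kappa$ outside a negligible set, $\chi_j(\kappa)\sim\kappa\lambda_j$ as $j\to\infty$. Equivalently,
$$
\#\{j:\ \chi_j(\kappa)\le R\}\sim\Bigl(\frac R{\kappa c_A}\Bigr)^{d/2},\qquad R\to+\infty .
$$
\end{theorem}
{\bf Proof.} Fix an admissible $\nu$ and $q>1$. Let $n_k$ be the integer given by Theorem \ref{trace} for $L=q^k$. We have $n_k/\sigma_{n_k}={\cal O}(q^{-k})$, so
$$
\int\sum_{k\geq k_0}\frac{h_{n_k}(\kappa)-\kappa\sigma_{n_k}+bn_k}{\sigma_{n_k}}\,d\nu(\kappa)<\infty .
$$
Hence $h_{n_k}(\kappa)/\sigma_{n_k}\to\kappa$ for $\nu$-almost every $\kappa$.

For such $\kappa$ all the $\chi_j$ are finite and tend to $+\infty$, so $h_n$ is eventually increasing. By (A), $\limsup\sigma_{n_{k+1}}/\sigma_{n_k}\le q^{d+2}$. It follows that $\limsup h_n/\sigma_n\le\kappa q^{d+2}$. We let $q\to1$ along a sequence and recall that $h_n\geq\kappa\sigma_n-bn$. This gives
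$$
h_n(\kappa)\sim\kappa\sigma_n\sim\frac{\kappa c_A}{1+2/d}\,n^{1+2/d}
$$
for $\nu$-almost every $\kappa$. The set where this fails is Borel by (\ref{rad}), and does not depend on $\nu$. So it is negligible.

Finally the sequence $\chi_j$ is non decreasing. For fixed $\eta\in\,]0,1[$ and $l=\lfloor\eta n\rfloor$ we thus have
$$
\frac{h_n-h_{n-l}}l\le\chi_n\le\frac{h_{n+l}-h_n}l .
$$
Letting $n\to\infty$ and then $\eta\to0$, we get $\chi_n\sim\kappa c_An^{2/d}$. \sq

\section{The 2-$d$ case}

We now prove the main result of the paper.

\begin{theorem}\label{complete}
Let $d=2$. For $\kappa$ outside a negligible set, the root vectors of the non zero eigenvalues of $M_\kappa$ span a dense subspace of $\cH$. The same holds for $M_\kappa^*$.
\end{theorem}
{\bf Proof.} By Theorem \ref{trace} and Fatou's lemma, the Borel condition
\begin{equation}\label{good}
\liminf_{n\to\infty}\frac{h_n(\kappa)-\kappa\sigma_n}n<\infty
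\end{equation}
holds almost everywhere for every admissible measure. So it holds outside a negligible set. Fix $\kappa$ satisfying (\ref{good}) and write $M=M_\kappa$. There are infinitely many multipliers. Let $W$ be the closed span of their root vectors, and assume that $V=W^\perp$ is not zero.

We claim that $V$ has infinite dimension. It is invariant under $M^*$, which is injective by Proposition \ref{basic}. If $\dim V$ were finite, $V$ would contain an eigenvector $g$ of $M^*$, with an eigenvalue $\bar\mu\neq0$. Let $\Pi_\mu$ be the Riesz projection of $M$ at $\mu$. Then $g=\Pi_\mu^*g$ and $\Pi_\mu g\in W$, so $\Vert g\Vert^2=\langle g,\Pi_\mu g\rangle=0$. This contradiction proves the claim.

Hence $M^*\vert_V$ has infinite rank. So does its adjoint $P_VM\vert_V$, where $P_V$ is the orthogonal projection on $V$. For every integer $K$ we can therefore choose orthonormal vectors $g_1,\dots,g_K$ in $V$ such that
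$$
c_K:=\Vert P_VMg_1\wedge\cdots\wedge P_VMg_K\Vert>0 .
$$

For each $n$ there is an $M$-invariant space $F\subset W$ of dimension $n$ on which $M$ has the eigenvalues $\mu_1,\dots,\mu_n$. Let $f_1,\dots,f_n$ be an orthonormal basis of $F$, and $P'$ the orthogonal projection on $F^\perp$. Since $P_V=P_VP'$, we have
\begin{align*}
\Vert\wedge^{n+K}M\Vert&\geq\Vert Mf_1\wedge\cdots\wedge Mf_n\wedge Mg_1\wedge\cdots\wedge Mg_K\Vert\\
&=\vert\mu_1\cdots\mu_n\vert\;\Vert P'Mg_1\wedge\cdots\wedge P'Mg_K\Vert\;\geq\;c_K\,e^{-Th_n}.
\end{align*}
We compare this with (\ref{vol}) and use $\sigma_{n+K}\geq\sigma_n+K\lambda_n$. This gives
$$
h_n-\kappa\sigma_n\geq\kappa K\lambda_n-b(n+K)+T^{-1}\log c_K .
$$
For $d=2$ we have $\lambda_n\sim c_An$, and $c_K$ does not depend on $n$. So the lower limit in (\ref{good}) is at least $\kappa c_AK-b$. As $K$ is arbitrary, this contradicts (\ref{good}). Thus $V=0$.

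The operator $M^*$ has the same numbers $h_n$, satisfies the same bound (\ref{vol}), and has an injective adjoint. So the argument applies to it as well. \sq

\begin{corollary}\label{decay}
Let $d=2$ and let $\kappa$ satisfy (\ref{good}). For every non zero solution $v$ of (\ref{eq}) there is an exponent $\chi=\chi_j(\kappa)$ such that
$$
\lim_{t\to\infty}t^{-1}\log\Vert v(t)\Vert=-\chi .
$$
Moreover $v$ is a finite sum of Floquet solutions of exponent $\chi$, up to a remainder ${\cal O}(e^{-\chi't})$ with $\chi'>\chi$.
\end{corollary}
{\bf Proof.} If all the Riesz projections $\Pi_{\mu_j}v(0)$ were zero, $v(0)$ would be orthogonal to the root vectors of $M^*$, hence zero. Let $\chi$ be the least exponent for which one of these projections is not zero. We split $v(0)$ along the circle $\vert\mu\vert=e^{-\chi T}$, and apply the spectral radius formula to the part of $M$ inside this circle. This gives both statements at the times $mT$. The other times follow from the bound $e^{bT}$ for the evolution over an interval of length at most $T$. \sq

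\begin{remark}
For $d=3$ the estimate (\ref{main}) still holds, but $\lambda_n=o(n)$. A finite number of missing directions is then too small a defect to be detected by this argument.
\end{remark}

\section{The non periodic case}

Here we consider the scalar equation (\ref{ad}), in any dimension $d\geq2$. The field $u$ is bounded on each finite time interval, with no periodicity and no further regularity. We have $b=0$ and $\Vert U_\kappa(t)\Vert\le1$ for $\Re\kappa>0$.

\begin{theorem}\label{energy}
There is a constant $C$, depending only on $\Omega$, such that for all $\kappa>0$ and $t>0$,
\begin{equation}\label{batch}
\boxed{\frac1\kappa\int_\kappa^{2\kappa}\log\frac1{\Vert U_{\kappa'}(t)\Vert}\,d\kappa'\le2\kappa\lambda_1t+\frac C\kappa\int_0^t\Vert u(s)\Vert_{L^2}^2\,ds .}
\end{equation}
\end{theorem}
{\bf Proof.} Fix $E$ in the first gap above $\lambda_1$, so that $\sigma_n=n\lambda_1$. The gradients of $e_1,\dots,e_n$ are bounded and $B^\dagger=-B$. Hence $c(t)\le C\int_0^t\Vert u\Vert_{L^2}^2ds$.

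Put $f(z)=D_t(z)e^{t\sigma_nz}$. By (\ref{vol}), $\vert f\vert\le1$ for $\Re z>0$. By (\ref{low}), $\kappa_0\log(1/\vert f(\kappa_0)\vert)\le c(t)$ for all large $\kappa_0$. We apply Proposition \ref{pot} to $z\mapsto f(\kappa z)$, with Lebesgue measure on $[1,2]$, the point $\kappa_0/\kappa$, and any $m>c(t)/\kappa$. So the mean of $\log(1/\vert f\vert)$ over $[\kappa,2\kappa]$ is at most $Cc(t)/\kappa$. Since $\Vert U_{\kappa'}(t)\Vert^n\geq\vert D_t(\kappa')\vert$, we obtain (\ref{batch}). \sq

Suppose that the time averages of $\Vert u\Vert^2_{L^2}$ are at most ${\cal E}$. By Fatou's lemma, the decay rate $\liminf_{t\to\infty}t^{-1}\log(1/\Vert U_{\kappa'}(t)\Vert)$ then has mean at most $2\kappa\lambda_1+C{\cal E}/\kappa$ over $[\kappa,2\kappa]$. This is the scaling predicted in \cite{mido} under an energy constraint. We do not reach the rate independent of $\kappa$ which is predicted there under an enstrophy constraint.

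The last result concerns a given initial value.

\begin{theorem}
Assume that $u$ is bounded on $[0,\infty[\,\times\Omega$. Let $v_0\in\cH$, $v_0\neq0$, and put $v_\kappa(t)=U_\kappa(t)v_0$. For $\kappa$ outside a negligible set,
$$
\limsup_{t\to\infty}t^{-1}\log\Vert v_\kappa(t)\Vert>-\infty,
$$
and there is a constant $C$ such that $\Vert v_\kappa(t)\Vert\geq e^{-Ct\log\log t}$ for all large $t$.
\end{theorem}
{\bf Proof.} Let $\Vert v_0\Vert=1$ and let $\nu$ be admissible. Choose $E$ such that $\Vert Qv_0\Vert\le\Vert Pv_0\Vert$, and put $\kappa_0=\max(\kappa_E,R_\nu)$. By Lemma \ref{cone}, $\Vert v_{\kappa_0}(t)\Vert\geq e^{-Ct}$ for $t\geq1$. So Proposition \ref{pot} applies, with $m=C't$, to
$$
f(\kappa)=\langle v_\kappa(t),v_{\kappa_0}(t)\rangle/\Vert v_{\kappa_0}(t)\Vert .
$$
We have $\vert f(\kappa)\vert\le\Vert v_\kappa(t)\Vert$. The first bound of the proposition and Fatou's lemma give the first assertion $\nu$-almost everywhere. The second bound gives, for a large constant $C$,
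$$
\nu\bigl\{\kappa:\ \Vert v_\kappa(2^j)\Vert<\exp(-C2^j\log j)\bigr\}\le C_\nu j^{-2}.
$$
We conclude by the Borel--Cantelli lemma, because $\Vert v_\kappa(t)\Vert$ is non increasing in $t$. The exceptional sets are Borel and do not depend on $\nu$, so they are negligible. \sq

The example of \cite{ro} shows that an exceptional set is necessary in this theorem.

\section{Appendix}

\subsection{Proof of Proposition \ref{pot}}

Let ${\rm supp}\,\nu\subset J=[r,R]$, with $r>0$ and $R\geq1$, and take $R_\nu=R$. The Blaschke factorization in the half-plane gives, for real $\kappa>0$,
$$
\log\frac1{\vert f(\kappa)\vert}=H(\kappa)+\sum_\zeta G(\kappa,\zeta),\qquad
G(\kappa,\zeta)=\log\Bigl\vert\frac{\kappa+\zeta}{\kappa-\zeta}\Bigr\vert\geq0 .
$$
Here $\zeta$ runs over the zeros of $f$, and $H$ is harmonic and non negative in the half-plane. By Harnack's inequality, $H(\kappa)\le(\kappa_0/\kappa)H(\kappa_0)\le m/r$ on $J$.

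Since $\vert\kappa+\zeta\vert^2-\vert\kappa-\zeta\vert^2=4\kappa\Re\zeta$, we have
$$
\frac{2\kappa\Re\zeta}{\vert\kappa+\zeta\vert^2}\le G(\kappa,\zeta)\le\frac{2\kappa\Re\zeta}{\vert\kappa-\zeta\vert^2}.
$$
At the point $\kappa_0\geq1$ the left inequality gives $\kappa_0G(\kappa_0,\zeta)\geq\Re\zeta/(1+\vert\zeta\vert^2)$. Therefore
$$
\sum_\zeta\frac{\Re\zeta}{1+\vert\zeta\vert^2}\le m .
$$
By the right inequality, the zeros at distance at least $r/2$ from $J$ contribute at most $Cm$ on $J$. The other zeros $\zeta_1,\dots,\zeta_l$ have real part at least $r/2$ and modulus at most $2R$, so $l\le C_1m$. On $J$ we thus have
$$
\log\frac1{\vert f(\kappa)\vert}\le Cm+\sum_{i=1}^l\log\frac{3R}{\vert\kappa-\zeta_i\vert},
$$
and each term of the sum is non negative. If $l=0$ there is nothing more to prove. Otherwise take $c_\nu=s/(2C_1)$, where $s$ is the exponent of $\nu$. By convexity of the exponential,
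$$
\exp\Bigl(\frac{c_\nu}m\log\frac1{\vert f(\kappa)\vert}\Bigr)\le\frac Cl\sum_{i=1}^l\Bigl(\frac{3R}{\vert\kappa-\zeta_i\vert}\Bigr)^{s/2}.
$$
The integrals $\int\vert\kappa-\zeta\vert^{-s/2}d\nu(\kappa)$ are bounded uniformly in $\zeta$, because $\nu$ is admissible. This proves the second bound. The first one follows from $x\le e^x$. \sq

\subsection{Backward uniqueness}

Let $\kappa>0$ and let $v$ solve (\ref{eq}), with $v(0)\neq0$. Since $Bv$ is locally square integrable in $\cH$, so are $v'$ and $Av$ on $]0,\infty[$. On an interval of positive times where $v\neq0$, the quotient $\rho=\Vert A^{1/2}v\Vert^2/\Vert v\Vert^2$ satisfies
$$
\rho'=\frac{-2\kappa\Vert(A-\rho)v\Vert^2-2\Re\langle Bv,(A-\rho)v\rangle}{\Vert v\Vert^2}\le\frac{\beta^2}{2\kappa}\,\rho .
$$
So $\rho$ does not blow up in finite time. As $(\log\Vert v\Vert)'\geq-\kappa\rho-b$, the solution never vanishes. The operator $U_\kappa(t)^*$ is the solution operator at time $t$ for the coefficient $s\mapsto B^\dagger(t-s)$, which also satisfies (B). So it is injective too. \sq

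\begin{thebibliography}{99}
\bibitem{abro} F. Aboud, D. Robert, Asymptotic expansion for nonlinear eigenvalue problems, arXiv preprint (2009).
\bibitem{avma} M. Avellaneda, A. Majda, An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows, Comm. Math. Phys. 138 (1991).
\bibitem{chhela} S. Chanillo, B. Helffer, A. Laptev, Nonlinear eigenvalues and analytic hypoellipticity, J. Funct. Anal. 209 (2004).
\bibitem{chlm} S.-N. Chow, K. Lu, J. Mallet-Paret, Floquet theory for parabolic differential equations, J. Differential Equations 109 (1994).
\bibitem{chr} T. Christiansen, Several complex variables and the distribution of resonances in potential scattering, Comm. Math. Phys. 259 (2005).
\bibitem{ekz} A. Eden, V. Kalantarov, S. Zelik, Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors, Russian Math. Surveys 68 (2013).
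\bibitem{gokr} I. Gohberg, M. Krein, Introduction to the theory of linear nonselfadjoint operators, Amer. Math. Soc. (1969).
\bibitem{hpry} M. Hairer, S. Punshon-Smith, T. Rosati, J. Yoo, Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations, arXiv preprint (2024).
\bibitem{he} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, Comment. Math. Helv. 58 (1983).
\bibitem{ku} P. Kuchment, Floquet theory for partial differential equations, Birkh\"auser (1993).
\bibitem{liha} W. Liu, G. Haller, Strange eigenmodes and decay of variance in the mixing of diffusive tracers, Physica D 188 (2004).
\bibitem{me} G. M\'etivier, Valeurs propres d'op\'erateurs d\'efinis par la restriction de syst\`emes variationnels \`a des sous-espaces, J. Math. Pures Appl. 57 (1978).
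\bibitem{mido} C. Miles, C. Doering, Diffusion-limited mixing by incompressible flows, Nonlinearity 31 (2018).
\bibitem{mi} A. I. Miloslavskii, Floquet theory for parabolic equations, Funct. Anal. Appl. 10 (1976).
\bibitem{pi} R. Pierrehumbert, Tracer microstructure in the large-eddy dominated regime, Chaos Solitons Fractals 4 (1994).
\bibitem{po} C.-C. Poon, Unique continuation for parabolic equations, Comm. Partial Differential Equations 21 (1996).
\bibitem{ro} K. Rowan, Superexponential dissipation enhancement on $\mathbb T^d$, arXiv preprint (2025).
\bibitem{si} B. Simon, Trace ideals and their applications, 2nd edition, Amer. Math. Soc. (2005).
\bibitem{te} R. Temam, Infinite-dimensional dynamical systems in mechanics and physics, 2nd edition, Springer (1997).
\bibitem{yu} V. I. Yudovich, Eleven great problems of mathematical hydrodynamics, Moscow Math. J. 3 (2003).
\end{thebibliography}

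\end{document}
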